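\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\ka}{\varkappa}
\newcommand{\ud}{\,{\rm d}}
\newcommand{\se}{{\rm e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Asymptotic stability of large Landau solutions\\ to the Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Landau solutions are stationary jets produced by a point force in a viscous incompressible fluid. Their asymptotic stability has been known only for small forces. We prove it for forces of arbitrary magnitude, with the possible exception of a discrete set of values. The perturbations have finite energy and are small in $L^3$, and no symmetry is imposed on them.
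\end{abstract}

\section{Introduction}

We consider the Cauchy problem for the Navier--Stokes system
\begin{equation}\label{NS}
 u_t-\Delta u+(u\cdot\nabla)u+\nabla p=F,\qquad \dv u=0,\qquad u(x,0)=u_0(x)
\end{equation}
in $\R^3\times(0,\infty)$. For each real $c$ with $|c|>1$, Landau \cite{La} found the stationary velocity field
\begin{equation}\label{Landau}
 v_c^1(x)=2\frac{c|x|^2-2x_1|x|+cx_1^2}{|x|(c|x|-x_1)^2},\qquad
 v_c^i(x)=2\frac{x_i(cx_1-|x|)}{|x|(c|x|-x_1)^2},\quad i=2,3.
\end{equation}
It corresponds to the force $F=(b(c)\delta_0,0,0)$, where $|b(c)|$ decreases from $\infty$ to $0$ as $|c|$ increases from $1$ to $\infty$, see \cite{CK}. So the flow is small when $|c|$ is large, and it turns into a fast and narrow jet as $|c|\to1$. By a theorem of \v Sver\'ak \cite{Sv}, these fields and their rotations exhaust the nonzero stationary solutions which are smooth away from the origin and homogeneous of degree $-1$.

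Karch and Pilarczyk \cite{KP} proved that $v_c$ is asymptotically stable under $L^2$-perturbations if $|c|$ is large enough. Their theorem was extended to other small flows in \cite{KPS,LY}, to other domains by Bradshaw and Palmer \cite{BP}, and to the MHD system by De Nitti, Wang and Zhang \cite{DWZ}. Further decay rates are due to Hishida and Schonbek \cite{HS}. Perturbations which are small in $L^3$ were treated by Li, Zhang and Zhang \cite{LZZ} and by Bradshaw and Wang \cite{BW}. In all these works the background flow is small, so that the Laplacian absorbs the terms which contain it. (One theorem of \cite{BP} assumes energy inequalities instead, but smallness is needed there to obtain them.)

Much less is known about large Landau solutions, even for the linearized stationary system. Kwon and Tsai \cite{KT} gave analytical and numerical evidence against axisymmetric discretely self-similar bifurcations. Shi and Zhang \cite{SZ} found, for every $c$, all solutions of the linearized system which are homogeneous of degree $-1$. Other degrees were studied by Jia and \v Sver\'ak \cite{JS} for small forces.

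In this work we remove the smallness of the Landau solution. For all $|c|>1$ outside a set which can accumulate only at $\pm1$, we show that a finite energy perturbation of $v_c$ which is small in $L^3$ gives rise to a global solution of \eqref{NS}, and that this solution converges to $v_c$. To our knowledge, this is the first stability theorem for arbitrarily large Landau solutions, also at the linear level.

\medskip
\textbf{Notation.} We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, $(\cdot,\cdot)$ for the inner product of $L^2$, and $L^qL^p$ for $L^q((0,\infty),L^p(\R^3))$. The subscript $\sigma$ marks spaces of divergence free fields, and $\mathbb P$ is the Leray projector. The space $V=\{z\in L^6_\sigma:\nabla z\in L^2\}$ has the norm $\|\nabla z\|_2$, and $V'$ is its antidual. In linear problems all spaces are complex. Constants $C$ may depend on $c$.

\section{Results and comments}

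If $u$ solves \eqref{NS} with $F=(b(c)\delta_0,0,0)$ and $u_0=v_c+w_0$, then $w=u-v_c$ solves
\begin{equation}\label{w}
\begin{gathered}
 w_t-\Delta w+(w\cdot\nabla)w+(w\cdot\nabla)v_c+(v_c\cdot\nabla)w+\nabla\pi=0,\\
 \dv w=0,\qquad w(x,0)=w_0(x).
\end{gathered}
\end{equation}
Since $|v_c(x)|\le C/|x|$, the Hardy inequality $\||x|^{-1}z\|_2\le2\|\nabla z\|_2$ shows that the form
\[
 a_c(z,\varphi)=(\nabla z,\nabla\varphi)-(v_c\otimes z+z\otimes v_c,\nabla\varphi)
\]
is bounded on $V$. It defines the linearized operator $\cL_c z=a_c(z,\cdot)$. As in \cite{KP}, a weak solution of \eqref{w} is a function $w\in C_w([0,\infty),L^2_\sigma)\cap L^2_{loc}([0,\infty),V)$ with $w(0)=w_0$ and
\begin{equation}\label{weak}
 (w(t),\varphi(t))+\int_s^t\big[a_c(w,\varphi)+(w\cdot\nabla w,\varphi)-(w,\varphi_\tau)\big]\ud\tau=(w(s),\varphi(s))
\end{equation}
for all $t\ge s\ge0$ and $\varphi\in C([s,t],H^1_\sigma)\cap C^1([s,t],L^2_\sigma)$. The parameters which we have to exclude form the set
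\[
 \Sigma=\{c\in\R:\ |c|>1,\ \ \cL_c+1:H^1_\sigma\to(H^1_\sigma)'\text{ is not invertible}\}.
\]
We begin with the linear result.

\begin{theorem}\label{th:lin}
The operator $\cL_c:V\to V'$ is an isomorphism for every $|c|>1$. For each $\delta>0$, the set $\Sigma$ has at most finitely many points with $|c|\ge1+\delta$. If $c\notin\Sigma$, then $-\cL_c$ generates a bounded analytic semigroup on $L^2_\sigma$, and $\|\se^{-t\cL_c}z_0\|_2\to0$ as $t\to\infty$ for every $z_0\in L^2_\sigma$.
\end{theorem}

A strong jet may transfer energy to a perturbation. We therefore allow a constant $M\ge1$ in the strong energy inequality:
\begin{equation}\label{energy}
 \|w(t)\|_2^2+\int_s^t\|\nabla w(\tau)\|_2^2\ud\tau\le M\|w(s)\|_2^2
\end{equation}
for $s=0$ and almost all $s>0$, and for all $t\ge s$. Our main result is the following.

\begin{theorem}\label{th:main}
Let $|c|>1$ and $c\notin\Sigma$.
\begin{itemize}
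\item[\rm(i)] There are $\varepsilon(c)>0$ and $M(c)\ge1$ such that, for each $w_0\in L^2_\sigma\cap L^3$ with $\|w_0\|_3\le\varepsilon(c)$, problem \eqref{w} has exactly one weak solution in $L^8L^4$. It satisfies \eqref{energy} with $M=M(c)$, and $\lim_{t\to\infty}\|w(t)\|_2=0$.
\item[\rm(ii)] For arbitrary $w_0\in L^2_\sigma$, every weak solution which satisfies \eqref{energy} with some $M$ tends to zero in $L^2$ as $t\to\infty$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
If, in either part of Theorem \ref{th:main}, also $w_0\in L^p$ with $\frac65<p<2$, then $\|w(t)\|_2\le Ct^{-\frac32(\frac1p-\frac12)}$ for all $t>0$.
\end{corollary}

In \cite{KP} it is assumed that $|(z\cdot\nabla v_c,z)|\le K(c)\|\nabla z\|_2^2$ with $K(c)<1$. In that case $c\notin\Sigma$ by the Lax--Milgram lemma, and the energy inequality of \cite{KP} implies \eqref{energy}. Hence part (ii) and Corollary \ref{cor} contain the main theorem of \cite{KP} and its corollary.

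Two questions remain open. We do not know whether $\Sigma$ is empty. Nor do we know whether, for a large Landau solution, weak solutions satisfying \eqref{energy} exist for all $w_0\in L^2_\sigma$: part (i) puts no restriction on $\|w_0\|_2$, but it does restrict $\|w_0\|_3$. We also claim no uniformity of $\varepsilon(c)$ and $M(c)$ as $|c|\to1$. This leaves room for the strong amplification of disturbances which is suggested by the parallel flow analysis of Batchelor and Gill \cite{BG}.

The main step of the proof is Theorem \ref{th:hom}, which takes the place of the inequality $K(c)<1$. In Section \ref{sec:lin}, Fredholm theory and scaling turn this purely stationary fact into resolvent estimates. The nonlinear problem is treated in Section \ref{sec:non}.

\section{Homogeneous solutions of the linearized system}\label{sec:hom}

\begin{theorem}\label{th:hom}
Let $|c|>1$ and $k\in\R$. Suppose that $(z,\pi)$ is a smooth complex solution of
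\begin{equation}\label{stat}
 -\Delta z+(z\cdot\nabla)v_c+(v_c\cdot\nabla)z+\nabla\pi=0,\qquad\dv z=0\qquad\text{in }\R^3\setminus\{0\},
\end{equation}
and that $z$ is homogeneous of degree $-\frac12+ik$. Then $z=0$.
\end{theorem}

We write \eqref{stat} on the unit sphere, as in \cite{Sv,SZ}. We then test it with the tangential part of $z$ divided by the function $E$ below, which is essentially the speed of the jet, and we add a similar test of the equation for the radial vorticity. Dividing by the background velocity is a classical device for Rayleigh's equation, and it was used for steady boundary layers by Guo and Nguyen \cite{GN}.

The reflection $x_1\mapsto-x_1$ exchanges $c$ and $-c$, so we assume $c>1$. Unless they act on $z$ or $v_c$, the operators $\nabla$, $\dv$, $\curl$, $\Delta$ in this section are those of $S^2$. Here $J=e_r\times$ and $\curl v=-\dv Jv$, and all integrals are over $S^2$. We put $r=|x|$ and
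\[
 s=\frac{x_1}{r},\quad \sigma=1-s^2,\quad y=c-s,\quad E=\frac{c^2-1}{y^2},\quad \ka=\frac{\sigma}{y^2},\quad \rho=\frac y\sigma,\quad D=y\,\partial_s .
\]
A prime denotes $\partial_s$. Then $v_c=r^{-1}\big(-2\nabla\log y+2(E-1)e_r\big)$ and
\begin{equation}\label{rel}
 |\nabla y|^2=\sigma,\qquad \frac{\Delta y}{y}=\frac{2s}{y}=\ka+E-1,\qquad DE=2E,\qquad D\ka=\ka+1-E.
\end{equation}
Let $\alpha=\frac12+ik$ and $a=\alpha+1$, so that $\bar a=2-\alpha=3-a$. Write $z=r^{\alpha-1}(v+fe_r)$ with a tangent field $v$ on $S^2$. The condition $\dv z=0$ reads $\dv v+af=0$, so it is enough to prove that $v=0$. We use the scalar unknowns
\[
 P=y\dv v,\qquad Q=-iy\curl v,\qquad X=v\cdot\nabla y,\qquad Y=-i\,v\cdot J\nabla y .
\]

\begin{lemma}
There is a smooth function $\Pi$ on $S^2$ such that
\begin{align}
 \alpha(2E-a)v-y^{-2}J\nabla(y^2\curl v)+\nabla\Pi&=0,\label{T}\\
 \big(-\Delta+\tfrac{2s}y+|a|^2-6E\big)P+a(2E-\alpha)(P+2X)+|a|^2y\Pi&=0,\label{R}\\
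 \big(-\Delta+\tfrac{2s}y+2-2E-\alpha a\big)Q+2\alpha E(Q-2Y)&=0.\label{I}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{stat}, the field $\curl\curl z+(\curl z)\times v_c+(\curl v_c)\times z$ is a gradient. It is homogeneous of degree $\alpha-3\ne-1$, so its potential can be taken in the form $-r^{\alpha-2}H$ with $H\in C^\infty(S^2)$. With $b=\curl v$ and $\omega=\alpha v-\nabla f$ we have
\begin{gather*}
 \curl z=r^{\alpha-2}(be_r+J\omega),\qquad \curl v_c=-2r^{-2}J\nabla E,\\
 \curl\curl z=r^{\alpha-3}\big((\dv\omega)e_r+(1-\alpha)\omega-J\nabla b\big).
\end{gather*}
The tangential and radial components of the equation are therefore
\begin{align*}
 (2E-a)\omega-y^{-2}J\nabla(y^2b)-2f\nabla E+\nabla H&=0,\\
 y^{-2}\dv(y^2\omega)+2v\cdot\nabla E-\bar aH&=0 .
\end{align*}
The first is \eqref{T} with $\Pi=H-(2E-a)f$. Multiply the second by $-ay$ and use $P=-ayf$, $\nabla E=-2E\nabla y/y$ and $y^{-1}\dv(y^2\nabla f)=(\Delta-\frac{2s}y)(yf)$. This gives \eqref{R}. Finally, \eqref{I} is the curl of \eqref{T} multiplied by $-iy$.
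\end{proof}

System \eqref{stat} is invariant under rotations about the $x_1$-axis and under the reflection $x_3\mapsto-x_3$. So we may assume that all scalar unknowns depend on the azimuthal angle $\phi$ through a factor $\se^{ij\phi}$ with an integer $j\ge0$. The functions $X,Y$ vanish at the poles $s=\pm1$, and
\begin{equation}\label{kin}
 DX=-P-j\rho Y,\qquad DY=-Q-j\rho X,\qquad y^2|v|^2=\frac{|X|^2+|Y|^2}{\ka}.
\end{equation}
In the rest of this section, \emph{a product of two unknowns written without a bar means the real part of the Hermitian product}. Thus $PX=\re(P\bar X)$ and $P^2=|P|^2$. The signs $\simeq$ and $\succeq$ mean that $=$ and $\ge$ hold after integration. Since $(yG)'=DG-G$, integration by parts takes the form
\begin{equation}\label{ibp}
 DG\simeq G\qquad\text{if $G$ vanishes at $s=\pm1$.}
\end{equation}

\begin{lemma}\label{l:id}
We have $\int\Phi=0$, where
\begin{align*}
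 \Phi={}&|\nabla P|^2+\big(\ka+\tfrac32-3E\big)P^2+|\nabla Q|^2+\big(\ka+\tfrac32+E\big)Q^2-QY-4k\im(Q\bar Y)\\
 &+\big(12E-\tfrac74\big)X^2+\big(4E-\tfrac54\big)Y^2+\big(\tfrac94E-\tfrac{27}{16}\big)y^2|v|^2\\
 &+k^2\Big[2(P+X)^2+2Q^2+X^2+Y^2+\big(E+\tfrac32+k^2\big)y^2|v|^2\Big].
\end{align*}
\end{lemma}

\begin{proof}
Put $\mu=k^2-\frac34$, so that $\alpha a=-\mu+2ik$. Take the inner products of \eqref{T}, \eqref{R}, \eqref{I} with $|a|^2y^2v$, $P+2X$, $Q-2Y$, respectively, and add the real parts. The terms with $\Pi$ cancel because $\dv(y^2v)=y(P+2X)$. We obtain
\begin{align*}
 0\simeq{}&|\nabla P|^2+|\nabla Q|^2+2(\nabla P\cdot\nabla X-\nabla Q\cdot\nabla Y)+\tfrac{2s}y(P^2+Q^2+2PX-2QY)\\
 &+(|a|^2-6E)P(P+2X)+(3E+\mu)(P+2X)^2+|a|^2\big(Q^2+(E+\mu)y^2|v|^2\big)\\
 &+(2-2E+\mu)Q(Q-2Y)+E(Q-2Y)^2-4k\im(Q\bar Y).
\end{align*}
By \eqref{kin}, $\Delta X=-(\sigma P/y)'+jQ/y$ and $\Delta Y=-(\sigma Q/y)'+jP/y$. The terms with $j$ cancel in $P\Delta X-Q\Delta Y$, and so
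\[
 2(\nabla P\cdot\nabla X-\nabla Q\cdot\nabla Y)\simeq(\sigma/y)'(P^2-Q^2)=(1-E)(P^2-Q^2).
\]
Next, $PX-QY=-\frac12D(X^2-Y^2)$. Together with \eqref{ibp}, this yields
\[
 \tfrac{2s}y(PX-QY)\simeq X^2-Y^2,\qquad PX\simeq QY-\tfrac12(X^2-Y^2).
\]
After the first two of these three relations are inserted, the real mixed terms are $(\frac32+6k^2)PX-(\frac52+2k^2)QY$. We apply the third one to $(\frac32+2k^2)PX$ and collect terms, using \eqref{rel} and $|a|^2=\frac94+k^2$. The result is $\Phi$.
\end{proof}

The lowest eigenvalue of the Hodge Laplacian on tangent fields of $S^2$ is $2$. Applied to $yv$, this gives
\begin{equation}\label{poin}
 (P+X)^2+(Q+Y)^2\succeq2y^2|v|^2.
\end{equation}
We need two more inequalities.

\begin{lemma}
Let $1\le l\le j$, let $h(s)$ be smooth and real, and let $Z\in C^\infty(S^2)$ depend on $\phi$ through $\se^{ij\phi}$. Then
\begin{equation}\label{gs}
 |\nabla Z|^2\succeq\ka\big(DZ+(ls\rho-h)Z\big)^2+\Big[(l+1)\big(l+h(E-1)\big)+\ka(lh-h^2-Dh)\Big]Z^2 .
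\end{equation}
Moreover, if $j\ge1$, then
\begin{equation}\label{Q}
 \int\frac{Q^2}{E}\le2\int EY^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $|\nabla Z|^2\ge\ka(DZ)^2+l^2Z^2/\sigma$. To get \eqref{gs}, expand the square and apply \eqref{ibp} to $G=\ka(ls\rho-h)Z^2$.

Now put $Z=yQ$. The real part of the inner product of \eqref{I} with $y^2Q$ is
\[
 \int\big(|\nabla Z|^2+|\alpha|^2Z^2\big)=4\re\Big(\alpha\int yEY\bar Z\Big).
\]
Here $|\nabla Z|^2\succeq2Z^2$ and $4|\alpha|\le\sqrt2\,(2+|\alpha|^2)$. Hence $\int Z^2\le2\int y^2E^2Y^2$, which is \eqref{Q} multiplied by $c^2-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hom} for $j\ge2$]
By \eqref{gs} with $l=2$ and $h=1$, we have $|\nabla Z|^2\succeq(3+3E+\ka)Z^2$ for $Z=P,Q$. Also
$2k^2Q^2-4k\im(Q\bar Y)-QY\ge-\frac12Q^2-\frac52Y^2$. Therefore
\[
 \Phi\succeq(4+2\ka)(P^2+Q^2)-4(X^2+Y^2)-2y^2|v|^2 .
\]
It follows from \eqref{kin} that $\ka(P^2+Q^2)\simeq|\nabla X|^2+|\nabla Y|^2\succeq6(X^2+Y^2)$. By \eqref{poin}, $P^2+Q^2+X^2+Y^2\succeq y^2|v|^2$. Thus $\Phi\succeq2y^2|v|^2$, and Lemma \ref{l:id} gives $v=0$.
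\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hom} for $j=1$]
We introduce
\[
 \xi=\frac{1-s}{y}\in(0,1),\qquad \zeta=1-\xi,\qquad \eta=\frac{1+s}{y}>0,\qquad \beta=\frac43\zeta .
\]
In these variables $c$ disappears from the formulas:
\[
 E=(1+\eta)\zeta,\qquad \ka=\xi\eta,\qquad 2\ka\rho=\eta+\xi,\qquad 2\ka s\rho=\eta-\xi,\qquad D\zeta=\zeta .
\]
The functions $P,Q,X,Y$ are $O(\sigma^{1/2})$ at the poles, so all integrals below converge.

\emph{Step 1. The gradient terms.} We use \eqref{gs} with $l=1$, taking $h=2-\frac32\xi$ for $P$ and $h=\frac12$ for $Q$. With $R=DP+(s\rho-2+\frac32\xi)P$ we get
\begin{align}
 |\nabla P|^2+(\ka+\tfrac32-3E)P^2&\succeq\ka R^2+\big[\tfrac12-\xi+3\xi^2+\tfrac54\ka+\eta\zeta(1-\tfrac{27}4\xi+\tfrac94\xi^2)\big]P^2,\label{s1}\\
 |\nabla Q|^2+(\ka+\tfrac32+E)Q^2&\succeq(\tfrac52+\tfrac54\ka)Q^2 .
\end{align}
Next, $\ka R^2\ge2\beta\ka RX-\beta^2\ka X^2$. Rule \eqref{ibp} for $G=\beta\ka PX$ gives
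$\beta\ka X\,DP\simeq\beta(E-1-\ka)PX+\beta\ka(P^2+\rho PY)$. Hence
\begin{equation}
 \ka R^2\succeq2\beta\ka P^2+\beta\big[\eta(3-8\xi+3\xi^2)-3\xi\big]PX+\beta(\eta+\xi)PY-\beta^2\ka X^2 .
\end{equation}

\emph{Step 2. The lower order terms.} The function $W=X-Y$ satisfies $DW=\rho W-(P-Q)$. Rule \eqref{ibp} for $G=\ka W^2$ gives $2\ka(P-Q)W\simeq(\ka+2\xi)W^2$, that is,
\[
 \ka(P^2+Q^2)\simeq\ka(P-\tfrac12W)^2+\ka(Q+\tfrac12W)^2+\xi W^2 .
\]
Since $\frac54(P-\frac12W)^2\ge2\beta P(P-\frac12W)-\frac45\beta^2P^2$ and $\frac45\beta^2\le\frac32\zeta^2$, we obtain
\begin{equation}
 \tfrac54\ka(P^2+Q^2)\succeq\beta\ka(2P^2-PW)-\tfrac32\zeta^2\ka P^2+\tfrac54\xi W^2 .
\end{equation}
Rule \eqref{ibp} for $G=XY$ gives $PY+QX+XY+\rho(X^2+Y^2)\simeq0$. We multiply this by $\frac{27}8$. By \eqref{Q} and the Schwarz inequality, $\frac{27}8QX\succeq-E(6X^2+Y^2)$, because $2(\frac{27}8)^2<24$. Moreover,
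\[
 \frac{27}8\rho+\frac{\frac94E-\frac{27}{16}}{\ka}=\frac{63}{16\xi}-\frac94+\frac{9\zeta}{16\ka}.
\]
Consequently,
\begin{equation}
 (\tfrac94E-\tfrac{27}{16})y^2|v|^2\succeq\tfrac{27}8(PY+XY)+\big(\tfrac{63}{16\xi}-\tfrac94\big)(X^2+Y^2)-E(6X^2+Y^2).
\end{equation}
Finally, $4(\frac52+2k^2)(k^2+\frac15)\ge1+16k^2$ for all real $k$, whence
\begin{equation}\label{s6}
 (\tfrac52+2k^2)Q^2-QY-4k\im(Q\bar Y)+k^2Y^2\ge-\tfrac15Y^2 .
\end{equation}

\emph{Step 3. Two quadratic forms.} We insert \eqref{s1}--\eqref{s6} into $\Phi$, drop the remaining terms with $k^2$, and use $E=\zeta+\eta\zeta$ and $\beta^2\ka\le\frac23\eta\zeta$. This gives $\Phi\succeq\eta\zeta\,\Phi_1+\Phi_0$, where
\begin{align*}
 \Phi_1={}&\big(1-\tfrac{35}{12}\xi+\tfrac{15}4\xi^2\big)P^2+4(1-3\xi+\xi^2)PX+\tfrac43(1+\xi)PY+\tfrac{16}3X^2+3Y^2,\\
 \Phi_0={}&\big(\tfrac12-\xi+3\xi^2\big)P^2-4\xi\zeta PX+\big(\tfrac{27}8+\tfrac43\xi\zeta\big)PY+\big(\tfrac{27}8-\tfrac52\xi\big)XY\\
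 &+\big(\tfrac{63}{16\xi}+2-\tfrac{19}4\xi\big)X^2+\big(\tfrac{63}{16\xi}-\tfrac7{10}-\tfrac74\xi\big)Y^2 .
\end{align*}
The minimum of $\Phi_1$ over $X$ and $Y$ equals $P^2/108$ times
\begin{equation}\label{p1}
 11+139\xi-502\xi^2+486\xi^3-81\xi^4=11\zeta^4+\xi\big(183\zeta^3-19\xi\zeta^2-57\xi^2\zeta+53\xi^3\big).
\end{equation}
In $\Phi_0$ we first use $XY\ge-\frac54X^2-\frac15Y^2$. The coefficient of $X^2$ becomes $\frac{63}{16\xi}-\frac{71}{32}-\frac{13}8\xi$, which is at least $\frac{16}3\zeta$ because $1/\xi\ge2-\xi$. Then we use $4\xi PX\le\frac{16}3X^2+\frac34\xi^2P^2$ and find
\[
 \Phi_0\ge\frac{2-4\xi+9\xi^2+3\xi^3}{4}P^2+\Big(\frac{27}8+\frac43\xi\zeta\Big)PY+\frac{63-22\xi-20\xi^2}{16\xi}Y^2 .
\]
The square of the middle coefficient is at most $\frac{23}2+10\xi\zeta$. So $\Phi_0\ge0$ if the following polynomial is positive:
\begin{multline}\label{p0}
 (2-4\xi+9\xi^2+3\xi^3)(63-22\xi-20\xi^2)-184\xi-160\xi^2\zeta\\
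 =126\zeta^5+26\xi^5+\xi\zeta\big(150\zeta^3-205\xi\zeta^2-24\xi^2\zeta+291\xi^3\big).
\end{multline}
The cubic forms on the right of \eqref{p1} and \eqref{p0} are positive, by $3\xi\zeta^2\le\xi^3+2\zeta^3$ and $3\xi^2\zeta\le2\xi^3+\zeta^3$. Thus $\Phi_0\ge0$ and $\Phi_1$ is positive definite. Lemma \ref{l:id} now gives $X=Y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hom} for $j=0$]
Let $v^\phi$ be the azimuthal part of the field $v$. Testing \eqref{T} with $y^2v^\phi$, we get $Q^2+(E+k^2-\frac34)Y^2/\ka\simeq0$. On the other hand, $Q^2\simeq(Q+Y)^2\succeq2Y^2/\ka$, by \eqref{ibp} and by \eqref{poin} for $v^\phi$. Hence $Y=Q=0$.

It remains to consider $X$, which is a smooth function of $s\in[-1,1]$ with $X(\pm1)=0$ and $P=-yX'$. Let $g=\sigma y^{-n}$ and $X=g\chi$. For real coefficients with $A_2$, $A_1$, $\sigma A_0$ smooth and $A_2(\pm1)=0$, integration by parts gives
\begin{equation}\label{jac}
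 A_2(X'')^2+A_1(X')^2+A_0X^2\simeq A_2g^2(\chi'')^2+B_1(\chi')^2+B_0\,X^2/g,
\end{equation}
where
\[
 B_1=A_1g^2+2A_2(g')^2-4A_2gg''-2A_2'gg',\qquad B_0=(A_2g'')''-(A_1g')'+A_0g .
\]
In both cases below, $A_2$, $A_1$ and $g$ are sums of powers of $y$, because $\sigma=2cy-y^2-(c^2-1)$. We express the results through $E$ and $\ka$ by means of $2c/y=1+E+\ka$.

\emph{Case $k^2\ge2$.} Since $|\nabla P|^2+\frac{2s}yP^2\simeq\sigma y^2(X'')^2$, the terms of $\Phi$ without $k$ reduce to the left side of \eqref{jac} with
\[
 A_2=\sigma y^2,\qquad A_1=y^2(\tfrac52-4E),\qquad A_0=12E-\tfrac74+(\tfrac94E-\tfrac{27}{16})/\ka .
\]
We take $n=2$, that is, $g=\ka$. Then
\[
 B_1=(\tfrac52+4E)y^2g^2,\qquad B_0=4E^2+4E\ka-\tfrac34E-\tfrac74\ka-\tfrac{27}{16}.
\]
The terms of $\Phi$ with $k$ are at least $(2\ka+2E+3)X^2/\ka$. So $\Phi\succeq X^2/\ka$, and $X=0$.

\emph{Case $k^2<2$.} Here we test \eqref{T} with $|a|^2yv$ and \eqref{R} with $(P+X)/y=X/y-X'$. The terms with $\Pi$ cancel again. Note that $y(-\Delta+\frac{2s}y)P=(\sigma y^2X'')'$ and $a(2E-\alpha)=3E+\mu+2ik(E-1)$. The real contributions of $(-\Delta+\frac{2s}y)P$, of $(|a|^2-6E)P$ and of $a(2E-\alpha)(P+2X)$ are the integrals of
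\begin{gather*}
 \sigma y(X'')^2+2\ka y(X')^2+2EX^2/y,\qquad\quad (|a|^2-6E)y(X')^2-6EX^2/y,\\
 (3E+\mu)y(X')^2+(15E+2\mu)X^2/y-2k(E-1)\im(X'\bar X),
\end{gather*}
and \eqref{T} contributes $|a|^2(E+\mu)X^2/(\ka y)$. We add them and drop some nonnegative terms with $k^2$:
\begin{equation}\label{low}
 0\succeq\Psi+2k^2X^2/y-2k(E-1)\im(X'\bar X).
\end{equation}
Here $\Psi$ is the left side of \eqref{jac} with
\[
 A_2=\sigma y,\qquad A_1=y(\tfrac32+2\ka-3E),\qquad yA_0=11E-\tfrac32+(\tfrac94E-\tfrac{27}{16})/\ka .
\]
For these coefficients, $B_1=yg^2\big[\frac{23}2-6n+(6n-5)E+2n(2-n)\ka\big]$. Expanding the square in $A_2g^2(\chi''-(3-2n)\chi'/y)^2\ge0$ and integrating by parts, we get $A_2g^2(\chi'')^2\succeq3(3-2n)(E-1)yg^2(\chi')^2$. Therefore, for $0\le n\le2$,
\[
 \Psi\succeq(\tfrac52+4E)yg^2(\chi')^2+U_n\frac{X^2}{\ka y},\qquad\text{where }U_n=y^{n-1}B_0 .
\]
Now $|\im(X'\bar X)|\le g|\chi'||X|$ and $(E-1)^2\le(\frac52+4E)(1+\frac14E)$. So \eqref{low} implies
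\begin{equation}\label{low2}
 0\succeq\big(U_n-\tfrac12E\ka\big)\frac{X^2}{\ka y}\qquad\text{for }0\le n\le2 .
\end{equation}
To compute $U_n$, we use that the operator $g\mapsto(A_2g'')''-(A_1g')'$ sends $y^\nu$ to
\[
 y^{\nu-1}\Big[\nu(\nu^2-1)(\nu-2)(1+E+\ka)-\nu(\nu-2)\big((\nu-1)^2-5\big)E-\nu^2\big(\nu^2-\tfrac32\big)\Big].
\]
This gives
\begin{align*}
 16\,U_{1/2}&=29+84E-88E^2+14\ka+152E\ka+9\ka^2,\\
 16\,U_2&=-19-132E+176E^2-16\ka-160E\ka .
\end{align*}
Hence $\frac23U_{1/2}+\frac13U_2\ge\frac{13}{16}+3E\ka$. The same combination of the inequalities \eqref{low2} shows that $X=0$.
\end{proof}

\section{Linearized equation}\label{sec:lin}

We first invert the stationary operator by the Mellin transform, following Kondrat'ev's method for conical points \cite{Ko}.

\begin{proposition}\label{p:iso}
For every $|c|>1$, the operator $\cL_c:V\to V'$ is an isomorphism.
\end{proposition}

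\begin{proof}
Let $\hat z(k)$ be the unitary Fourier transform of $r^{1/2}z$ in the variable $\log r$. For $Z\in H^1(S^2,\C^3)$, put $Z_k(x)=r^{-1/2+ik}Z(x/r)$ and
\[
 \|Z\|_{(k)}^2=\int_{S^2}|\nabla Z_k|^2=\int_{S^2}\big(|\nabla_{S^2}Z|^2+(\tfrac14+k^2)|Z|^2\big).
\]
Let $V_k$ consist of those $Z$ for which $\dv Z_k=0$, with this norm. By the Plancherel theorem, $z\mapsto\hat z$ is a unitary map of $V$ onto the direct integral of the spaces $V_k$, and $a_c(z,\varphi)=\int_\R a_{c,k}(\hat z(k),\hat\varphi(k))\ud k$, where
\[
 a_{c,k}(Z,W)=\int_{S^2}\big(\nabla Z_k-v_c\otimes Z_k-Z_k\otimes v_c\big):\overline{\nabla W_k}.
\]
We must show that the operators $T_k:V_k\to V_k'$ of these forms have uniformly bounded inverses. We have $\re a_{c,k}(Z,Z)\ge\frac12\|Z\|_{(k)}^2-C\|Z\|_{L^2(S^2)}^2$. This gives uniform coercivity for large $|k|$. By the Rellich theorem, it also shows that each $T_k$ is Fredholm of index zero.

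Suppose that $T_kZ=0$. For every divergence free $\varphi\in C_c^\infty(\R^3\setminus\{0\})$ we have $\hat\varphi(k)\in V_k$ and $a_c(Z_k,\varphi)=\sqrt{2\pi}\,a_{c,k}(Z,\hat\varphi(k))=0$. So $Z_k$ solves \eqref{stat} with some pressure, and it is smooth by interior regularity for the Stokes system. Theorem \ref{th:hom} gives $Z=0$. Hence every $T_k$ is invertible.

Finally, $v\mapsto v-(\frac32+ik)^{-1}(\dv v)e_r$ identifies $V_k$ with the fixed space of tangent fields $v\in H^1$ with $\dv v\in H^1$. After this identification $T_k$ is norm continuous in $k$, so the inverses are bounded on compact intervals.
\end{proof}

Put $\gamma=1/c$. By \eqref{Landau}, $|x|v_c$ extends to a holomorphic function of $\gamma$ in the unit disc with values in $L^\infty$, and it vanishes at $\gamma=0$. Thus $\cL=\cL_c$ is holomorphic in $\gamma$, and at $\gamma=0$ it is the Stokes operator.

\begin{lemma}\label{l:fred}
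For $\gamma\in(-1,1)$ and $\lambda\in\C\setminus(-\infty,0]$, the operator $\cL+\lambda:H^1_\sigma\to(H^1_\sigma)'$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
Let $z_n\rightharpoonup0$ in $H^1_\sigma$ and $(\cL+\lambda)z_n\to0$. We claim that $z_n\to0$ in norm.

Take $\varphi_n=(1-\Delta)^{-1}z_n$ as a test function. Since $\nabla\varphi_n\rightharpoonup0$ in $H^2$, this sequence is bounded in $L^2$ and tends to zero locally uniformly. So $\||x|^{-1}\nabla\varphi_n\|_2\to0$, and the terms with $v_c$ tend to zero. In terms of the Fourier transform $\mathcal F$ on $\R^3$, what is left is
\[
 \int_{\R^3}\frac{|\xi|^2+\lambda}{|\xi|^2+1}\,|\mathcal Fz_n(\xi)|^2\ud\xi\to0 .
\]
The fraction takes values in the segment joining $\lambda$ to $1$, which does not contain $0$. Hence $\|z_n\|_2\to0$, and so $\cL z_n\to0$ in $(H^1_\sigma)'$.

Now let $\varphi\in V$ with $\|\nabla\varphi\|_2\le1$, and split it into the parts $\varphi^{\rm l}$ and $\varphi^{\rm h}$ with frequencies $|\xi|\le1$ and $|\xi|>1$. Then $\|\varphi^{\rm h}\|_{H^1}\le\sqrt2$, so $a_c(z_n,\varphi^{\rm h})\to0$ uniformly in $\varphi$. Integration by parts and the Hardy inequality for $\nabla\varphi^{\rm l}$ give
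\[
 |a_c(z_n,\varphi^{\rm l})|\le C\|z_n\|_2\|\nabla^2\varphi^{\rm l}\|_2\le C\|z_n\|_2 .
\]
Thus $\cL z_n\to0$ in $V'$, and Proposition \ref{p:iso} gives $\|\nabla z_n\|_2\to0$. This proves the claim.

By the claim, $\cL+\lambda$ has a finite dimensional kernel and closed range. The index of such operators is locally constant \cite[Ch.~IV, \S5]{Ka}. It is zero at $\gamma=0$, hence for all $\gamma\in(-1,1)$.
\end{proof}

We shall use the analytic Fredholm theorem \cite[Sec.~XI.8]{GGK} twice. It states that a holomorphic family of Fredholm operators on a connected open set $\Omega\subset\C$, which is invertible at one point, is invertible outside a set with no accumulation point in $\Omega$.

\begin{proof}[Proof of Theorem \ref{th:lin}]
The first assertion is Proposition \ref{p:iso}. By Lemma \ref{l:fred}, $\cL+1$ is Fredholm for $\gamma$ in a connected complex neighbourhood of $(-1,1)$. It is invertible at $\gamma=0$. So each compact subset of $(-1,1)$ contains only finitely many $\gamma$ at which it is not invertible. This is the assertion about $\Sigma$.

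Fix $c\notin\Sigma$. The family $\lambda\mapsto\cL+\lambda$ is invertible at $\lambda=1$, so the set of $\lambda\in\C\setminus(-\infty,0]$ where it is not invertible is discrete. On the other hand, $v_c$ is homogeneous of degree $-1$, so for $\ell>0$
\[
 a_c\big(z(\ell\,\cdot),\varphi(\ell\,\cdot)\big)+\ell^2\lambda\big(z(\ell\,\cdot),\varphi(\ell\,\cdot)\big)=\ell^{-1}\big[a_c(z,\varphi)+\lambda(z,\varphi)\big].
\]
Thus that set is a union of rays, and it must be empty. The inverses are bounded on the compact arc $|\lambda|=1$, $|\arg\lambda|\le\frac34\pi$. Rescaling, we see that for $f,G\in L^2$ the solution of $(\cL+\lambda)z=f+\dv G$ in $(H^1_\sigma)'$ satisfies
\begin{equation}\label{res}
 |\lambda|^{1/2}\|z\|_2+\|\nabla z\|_2\le C\big(|\lambda|^{-1/2}\|f\|_2+\|G\|_2\big),\qquad|\arg\lambda|\le\tfrac34\pi .
\end{equation}
The same is true of the adjoint operator $\cL^*$.

By \eqref{res}, the parts of $-\cL$ and $-\cL^*$ in $L^2_\sigma$ generate bounded analytic semigroups, which are adjoint to each other. Their representation by contour integrals gives
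\begin{equation}\label{sg}
 \|\se^{-t\cL}z_0\|_2+t^{1/2}\|\nabla\se^{-t\cL}z_0\|_2+t\|\cL\se^{-t\cL}z_0\|_2\le C\|z_0\|_2,
\end{equation}
and likewise for $\cL^*$. Hence $\se^{-t\cL}z_0\to0$ for $z_0$ in the range of $\cL$, and so for $z_0$ in its closure. This closure is $L^2_\sigma$, because $\cL^*$ is injective by Proposition \ref{p:iso}.
\end{proof}

From now on $c\notin\Sigma$. Estimate \eqref{sg} for $\cL^*$, the Sobolev inequality and duality give, as in \cite{KP},
\begin{equation}\label{Lp}
 \|\se^{-t\cL}\mathbb P\dv G\|_2\le Ct^{-\frac12}\|G\|_2,\qquad
 \|\se^{-t\cL}z_0\|_2\le Ct^{-\frac32(\frac1p-\frac12)}\|z_0\|_p\quad(\tfrac65\le p\le2).
\end{equation}
Let $\cE$ be the space of $z\in C([0,\infty),L^2_\sigma)$ with finite norm $\|z\|_\cE=\|z\|_{L^\infty L^2}+\|\nabla z\|_{L^2L^2}$, and let
\[
 \cS G(t)=\int_0^t\se^{-(t-\tau)\cL}\mathbb P\dv G(\tau)\ud\tau .
\]

\begin{proposition}\label{p:max}
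Let $z_0\in L^2_\sigma$ and $G\in L^2L^2$. Then $z=\se^{-t\cL}z_0+\cS G$ is a weak solution of $z_t+\cL z=\mathbb P\dv G$, and
\begin{align}
 \|z\|_\cE&\le C\big(\|z_0\|_2+\|G\|_{L^2L^2}\big),\label{m1}\\
 \|z\|_{L^8L^4}&\le C\big(\|z_0\|_3+\|G\|_{L^4L^2}\big).\label{m2}
\end{align}
\end{proposition}

\begin{proof}
First let $z_0=0$. By density we may take $G\in C_c^\infty((0,\infty),L^2)$. The Laplace transform of $\nabla z$ is obtained from that of $G$ by applying $m(\lambda)=\nabla(\cL+\lambda)^{-1}\dv$. By \eqref{res}, $m$ is a bounded holomorphic function in $|\arg\lambda|<\frac34\pi$, with values in the operators on $L^2$. The Cauchy estimates give $\|m(\delta+i\tau)\|+|\tau|\|m'(\delta+i\tau)\|\le C$ uniformly in $\delta>0$. By the Mikhlin theorem for functions with values in a Hilbert space \cite[Thm.~6.1.6]{BL}, such a multiplier is bounded on $L^q(\R,L^2)$ for $1<q<\infty$. We apply it to $\se^{-\delta t}G$ and let $\delta\to0$. This gives $\|\nabla z\|_{L^qL^2}\le C\|G\|_{L^qL^2}$.

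By the Hardy inequality, $G_1=G-v_c\otimes z-z\otimes v_c$ obeys the same bound. Comparing Laplace transforms, we find
\[
 z(t)=\int_0^t\se^{(t-\tau)\Delta}\mathbb P\dv G_1(\tau)\ud\tau .
\]
So $z$ is a weak solution, and \eqref{m1} is the energy estimate for the heat equation. Moreover, $\|z(t)\|_4\le C\int_0^t(t-\tau)^{-7/8}\|G_1(\tau)\|_2\ud\tau$. The Hardy--Littlewood--Sobolev inequality, with $q=4$, gives \eqref{m2}.

Now let $G=0$ and $h=\se^{t\Delta}z_0$. The resolvent identity yields $z=h-\cS(v_c\otimes h+h\otimes v_c)$. Since $\|h\|_\cE+\||x|^{-1}h\|_{L^2L^2}\le C\|z_0\|_2$, we get \eqref{m1}. For \eqref{m2} we use the heat estimate
\[
 \|h\|_{L^8L^4}+\|h\|_{L^{16/5}L^8}\le C\|z_0\|_3,
\]
which follows from the Marcinkiewicz theorem, see \cite{Gi}. The H\"older inequality inside and outside the ball of radius $\ell$ gives $\||x|^{-1}h\|_2\le C(\ell^{1/8}\|h\|_8+\ell^{-1/4}\|h\|_4)$. Optimizing in $\ell$, we get $\||x|^{-1}h\|_2\le C\|h\|_8^{2/3}\|h\|_4^{1/3}$. Hence $\||x|^{-1}h\|_{L^4L^2}\le C\|z_0\|_3$, and \eqref{m2} follows from the first case.
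\end{proof}

\section{Asymptotic stability of weak solutions}\label{sec:non}

With the linear estimates at hand, decay follows from the averaging argument of Borchers and Miyakawa \cite{BM}, which was also used in \cite{KP}. Existence follows from a contraction argument in the spirit of Kato \cite{K84} and Giga \cite{Gi}.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $w$ be a weak solution and let $\psi$ belong to the domain of $\cL^*$ in $L^2_\sigma$. Then $\varphi(\tau)=\se^{-(s-\tau)\cL^*}\psi$ is admissible in \eqref{weak} on $[0,s]$, and we obtain
\begin{equation}\label{duh}
 (w(s),\psi)=(\se^{-s\cL}w_0,\psi)+\int_0^s\big(w\otimes w,\nabla\se^{-(s-\tau)\cL^*}\psi\big)\ud\tau .
\end{equation}

We start with part (ii). By \eqref{duh}, \eqref{sg} and the inequality $\|w\|_4\le C\|w\|_2^{1/4}\|\nabla w\|_2^{3/4}$,
\[
 \|w(s)\|_2\le\|\se^{-s\cL}w_0\|_2+C\int_0^s(s-\tau)^{-\frac12}\|w(\tau)\|_2^{\frac12}\|\nabla w(\tau)\|_2^{\frac32}\ud\tau .
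\]
Inequality \eqref{energy} shows that $\nabla w\in L^2L^2$ and that $\|w(t)\|_2\le\sqrt M\|w(s)\|_2$ for almost all $s<t$. We average over $s\in(0,t)$ and use the Fubini theorem and the H\"older inequality:
\begin{equation}\label{av}
 \|w(t)\|_2\le\frac Ct\int_0^t\|\se^{-s\cL}w_0\|_2\ud s+Ct^{-\frac12}\Big(\int_0^t\|w(\tau)\|_2^2\ud\tau\Big)^{\frac14}.
\end{equation}
Here $C$ depends also on $M$ and $\|w_0\|_2$. The first term tends to zero by Theorem \ref{th:lin}, and the second is $O(t^{-1/4})$. This proves (ii).

To prove (i), we solve the equation
\begin{equation}\label{mild}
 w=\se^{-t\cL}w_0-\cS(w\otimes w).
\end{equation}
Since $\cE\subset L^{8/3}L^4$, we have
\begin{equation}\label{bil}
 \|w\otimes z\|_{L^2L^2}\le C\|w\|_{L^8L^4}\|z\|_\cE,\qquad\|w\otimes w\|_{L^4L^2}\le\|w\|_{L^8L^4}^2 .
\end{equation}
Let $C_0$ be a common constant in \eqref{m1} and \eqref{m2}, and let $\|w_0\|_3\le\varepsilon$. The set of real $w\in\cE$ with $\|w\|_{L^8L^4}\le2C_0\varepsilon$ is closed in $\cE$. If $\varepsilon=\varepsilon(c)$ is small, then the right side of \eqref{mild} maps this set into itself, by \eqref{m2} and \eqref{bil}. It is a contraction in the norm of $\cE$, by \eqref{m1} and \eqref{bil}. The fixed point $w$ is a weak solution of \eqref{w} by Proposition \ref{p:max}.

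For each $s\ge0$, the function $w(s+\cdot)$ solves \eqref{mild} with the datum $w(s)$. Hence
\[
 \|w(s+\cdot)\|_\cE\le C_0\|w(s)\|_2+C\varepsilon\|w(s+\cdot)\|_\cE .
\]
For $C\varepsilon\le\frac12$ this gives \eqref{energy} with $M=4C_0^2$. So $\|w(t)\|_2\to0$ by part (ii).

Any other weak solution $\tilde w\in L^8L^4$ satisfies \eqref{mild}, by \eqref{duh}. Divide $[0,T]$ into finitely many intervals on which the $L^8L^4$ norms of $w$ and $\tilde w$ are small. Estimates \eqref{m1} and \eqref{bil}, applied on one interval after another, give $\tilde w=w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $d=\frac32(\frac1p-\frac12)<\frac12$. By \eqref{Lp}, the first term in \eqref{av} is at most $Ct^{-d}$. If $\|w(t)\|_2\le C(1+t)^{-\theta}$ with $0\le\theta<\frac12$, then \eqref{av} gives the same bound with $\theta$ replaced by $\min\{d,\frac14+\frac\theta2\}$. The iterates of $\theta\mapsto\frac14+\frac\theta2$ starting from $0$ tend to $\frac12$, so we reach $\theta=d$ after finitely many steps.
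\end{proof}

\end{document}
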